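\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem{Question}[equation]{Question}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}

\title[Levels in arrangements of algebraic surfaces]{On the number of vertices on a level in an arrangement of algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use polynomial partitioning to show that a single level in an arrangement of $n$ semialgebraic surfaces of bounded complexity in $\R^d$ has $O(n^{d-\delta})$ vertices, where $\delta>0$ depends only on $d$. In $\R^3$ our bound is $O(n^{3-1/27}\log^{2/3}n)$. For $d\ge3$, the trivial bound $O(n^d)$ had been improved only for special families, such as hyperplanes.
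\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a family of $n$ continuous semialgebraic functions $f\colon\R^{d-1}\to\R$, where $d\ge2$. We identify each function with its graph in $\R^d$ and call it a \emph{surface}. Every surface is assumed to have \emph{complexity} at most $b$: it is defined by a Boolean combination of at most $b$ polynomial inequalities of degree at most $b$. A point $p=(x,z)\in\R^{d-1}\times\R$ is a \emph{vertex} if it lies on exactly $d$ surfaces and they cross transversally there. This means that the $d$ functions are $C^1$ near $x$ and that their gradients at $x$ are affinely independent. The \emph{level} of a point is the number of surfaces passing strictly below it. There are $O(n^d)$ vertices in all, and we ask how many of them can have the same level.

In the plane the trivial bound has been beaten in great generality. For lines the question is dual to the $k$-set problem, where Lov\'asz \cite{Lov} obtained the exponent $3/2$ and Dey \cite{Dey} the exponent $4/3$. Tamaki and Tokuyama \cite{TamTok} treated parabolas by cutting them into pseudo-segments, and Chan proved the following.

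\begin{Theorem}[\cite{Cha2}]
Consider the graphs of $n$ continuous functions on $\R$ in general position, any two of which meet at most $e$ times. Then each level has $O(n^{2-1/(2e)})$ vertices.
\end{Theorem}

For algebraic curves of any fixed degree, Sharir and Zahl \cite{ShaZah} obtained the exponent $5/3$, up to logarithmic factors.

In higher dimensions most of what is known concerns hyperplanes. For them a bound $O(n^{d-\delta})$ was proved by B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL} when $d=3$. For all $d$ it follows from the work of Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} and of \v Zivaljevi\'c and Vre\'cica \cite{ZivVre}; see \cite{SST,Rub} for better exponents. T\'oth \cite{Tot} constructed levels with $n^{d-1}e^{\Omega(\sqrt{\log n})}$ vertices. The upper bounds use the duality between hyperplanes and points, and they leave open the first question that one would ask about curved surfaces.

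\begin{Question}\label{q:main}
Fix $d\ge3$ and $b$. Does every level in an arrangement of $n$ surfaces of complexity at most $b$ in $\R^d$ have $o(n^d)$ vertices?
\end{Question}

The closest earlier result is again due to Chan.

\begin{Theorem}[\cite{Cha3}]
In an arrangement of $n$ pseudo-planes or pseudo-spherical patches in $\R^3$, each level has $O(n^{2.997})$ vertices.
\end{Theorem}

The main hypothesis here is that any three surfaces have at most two common points, which already fails for graphs of quadratic polynomials. To our knowledge Question \ref{q:main} has remained open for every $d\ge3$, even for graphs of polynomials of a fixed degree.

We answer it with a power saving. Our method comes from the work of Hablicsek and Scherr \cite{HabSch} on rich lines. They take a polynomial partition of large degree, count the pairs of points that share a cell, and deal with the zero set by differentiating a polynomial at a joint. We carry out such a count in the space of tangent directions, with $d$-tuples of surfaces in place of pairs of points. It shows that at most vertices the surfaces cross as hyperplanes would. A second partition, whose zero set is handled by the joints argument, then brings us to a situation where the proof for hyperplanes applies.

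\section{Main results}

From now on, implied constants and the word ``bounded'' may depend on $d$ and $b$, and on nothing else. For $u_1,\dots,u_d\in\R^{d-1}$ we write $[u_1,\dots,u_d]$ for the sign of the determinant with rows $(1,u_1),\dots,(1,u_d)$. We put
\[\kappa=\min\{2^{2d-3},\,16d^2\}.\]

Our first theorem compares an arbitrary arrangement with an arrangement of hyperplanes.

\begin{Theorem}\label{thm:slopes}
Let $F$ be a family of $n$ surfaces of complexity at most $b$ in $\R^d$, and let $D$ be a positive integer. After adding a suitable, arbitrarily small affine function to each member of $F$, one can find a non-zero polynomial $G$ on $\R^d\times\R^{d-1}$ of degree $O(D^\kappa)$, and a non-empty open set $C^*\subseteq\R^{d-1}$ for each connected component $C$ of $\{G\ne0\}$, with the following properties.
\begin{enumerate}
\item Every point $p=(x,z)$ on at least $d$ surfaces is a vertex, and $G(p,\nabla f(x))\neq0$ for each surface $f$ through $p$.
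\item The following holds for all but $O(n^d/D)$ vertices $p=(x,z)$. If $f_1,\dots,f_d$ are the surfaces through $p$, and $C_i$ is the component containing $(p,\nabla f_i(x))$, then
\[[\nabla f_1(x),\dots,\nabla f_d(x)]=[q_1,\dots,q_d]\qquad\text{whenever }q_i\in C_i^*\text{ for all }i.\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
In other words, $G$ cuts the surfaces into patches, and each patch can be given a constant slope so that the slopes predict the orientation of almost every crossing. This plays the role that cutting into pseudo-segments plays in the plane.
\end{Remark}

From Theorem \ref{thm:slopes} we deduce the answer to Question \ref{q:main}. Below, $s=s(d)$ is the exponent in Theorem \ref{thm:sel}.

\begin{Theorem}\label{thm:main}
In an arrangement of $n\ge2$ surfaces of complexity at most $b$ in $\R^d$, each level has $O(n^{d-\delta})$ vertices, where
\[\delta=\frac1{s(\kappa+1)}.\]
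For $d=3$, each level has $O(n^{3-1/27}\log^{2/3}n)$ vertices.
\end{Theorem}

The saving $\delta$ does not depend on $b$, and $1/\delta$ can be taken to be polynomial in $d$. We do not claim that the exponent is sharp. For hyperplanes and for plane curves, the results quoted above are stronger.

\begin{Remark}
Theorem \ref{thm:main} also holds for functions defined only on open subsets of $\R^{d-1}$, under the usual assumption that no vertex lies over the boundary of a domain. Indeed, let $f$ have domain $U$. Let $f_M$ be $f$ truncated to $[-M,M]$, and put $\rho(x)=\min\{1,M\operatorname{dist}(x,\R^{d-1}\setminus U)\}$. The function equal to $\rho f_M+(1-\rho)M$ on $U$ and to $M$ elsewhere is continuous and has bounded complexity. For large $M$, this replacement preserves every vertex and its level.
\end{Remark}

Our principal tool is polynomial partitioning. It is due to Guth and Katz \cite{GutKat} for points, and to Guth \cite{Gut} in general.

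\begin{Theorem}[Polynomial partitioning]\label{thm:part}
Let $\cL$ be a finite family of semialgebraic subsets of $\R^N$ of dimension at most $j<N$ and bounded complexity, with $N$ bounded, and let $D\ge1$. There is a non-zero polynomial $P$ of degree at most $D$ such that $\{P\neq0\}$ has $O(D^N)$ connected components, called cells, and each cell meets $O(\abs{\cL}/D^{N-j})$ members of $\cL$.
\end{Theorem}

Guth states this for varieties. The form above follows because each member of $\cL$ lies in a real variety of the same dimension and bounded complexity. Repeated members are allowed, since equal varieties can be told apart by adding a point to each. We use the following bound of Barone and Basu in the same way.

\begin{Theorem}[\cite{BarBas}]\label{thm:comp}
Let $\Gamma\subseteq\R^N$ be semialgebraic of dimension at most $j$ and bounded complexity, with $N$ bounded. If $H$ is a polynomial of degree at most $r$, where $r\geq1$, then $\Gamma\cap\{H\ne0\}$ has $O(r^j)$ connected components.
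\end{Theorem}

From the theory of $k$-sets we need the second selection lemma.

\begin{Theorem}[\cite{ABFK,ZivVre,NivSha}]\label{thm:sel}
For each $d\ge2$ there are $s\ge1$ and $c_1,c_2>0$ with the following property. Take $N$ points in general position in $\R^{d-1}$ and any $t$ of the full-dimensional simplices that they span. Then some point is interior to at least
\[c_1\frac{t^s}{N^{d(s-1)}}-c_2N^{d-1}\]
of these simplices. For $d=3$ the first term may be replaced by $c_1t^3/(N^6\log^2N)$.
\end{Theorem}

The second term accounts for simplices that have the selected point on their boundary; see \cite[Lemma 9.1.2 and Theorem 9.2.1]{Mat}. Rubin \cite{Rub} showed that $s$ can be taken polynomial in $d$. The optimal exponent is the subject of the recent preprint \cite{Sharp}, which we do not use.

We also use standard facts on dimension, quantifier elimination and cylindrical decomposition of semialgebraic sets, for which we refer to \cite{BPR}. Algebraicity is essential to our argument, whereas Chan's hypotheses are topological. This suggests the following problem.

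\begin{Question}
Consider the graphs of $n$ smooth functions on $\R^2$. Suppose that any two meet transversally in at most $b$ connected curves, and that any three meet in at most $b$ points. Does each level have $o(n^3)$ vertices?
\end{Question}

\section{Proof of the main theorems}

Theorem \ref{thm:slopes} involves two spaces of dimension $2d-1$. The first has coordinates $(p,u)\in\R^d\times\R^{d-1}$, and $(p,u)$ stands for the hyperplane through $p$ with gradient $u$. The second has coordinates $(p,\theta,w)\in\R^d\times\R^{d-2}\times\R$, and $(p,\theta,w)$ stands for the direction $(1,\theta,w)$ at $p$. We say that $(p,u)$ \emph{sees} a subset $A$ of the second space if the hyperplane contains a direction from $A$ at $p$, that is, if
\[\bigl(p,\theta,(1,\theta)\cdot u\bigr)\in A\quad\text{for some }\theta\in\R^{d-2}.\]
The \emph{lift} of a surface $f$ is its set of tangent directions,
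\[L(f)=\bigl\{\bigl(x,f(x),\theta,(1,\theta)\cdot\nabla f(x)\bigr) : f\text{ is }C^1\text{ near }x,\ \theta\in\R^{d-2}\bigr\}.\]
It has bounded complexity and dimension $2d-3$. For $d=2$ this is the lift used in \cite{ESZ,ShaZah}, and the first construction below then resembles one step of the cutting procedure of \cite{AroSha,ShaZah}.

\begin{Lemma}\label{lem:cells}
Let $\cL$ be a finite non-empty family of lifts of surfaces of bounded complexity, and let $D$ be a positive integer. There are a finite family $\cA$ of open sets with dense union in the $(p,\theta,w)$-space, a family $\cY$ of non-empty open sets in the $(p,u)$-space, and a non-zero polynomial $G(p,u)$ of degree $O(D^\kappa)$, such that:
\begin{enumerate}
\item[(a)] If $\alpha_A$ is the fraction of the members of $\cL$ that meet $A$, then $\sum_{A\in\cA}\alpha_A^d=O(1/D)$.
\item[(b)] Each connected component of $\{G\ne0\}$ lies in a member of $\cY$.
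\item[(c)] If one point of $Y\in\cY$ sees $A\in\cA$, then every point of $Y$ sees $A$.
\item[(d)] Under the map $(p,u)\mapsto p$, each $Y\in\cY$ has a connected image and connected fibers. Any two of these images are equal or disjoint.
\end{enumerate}
\end{Lemma}

\begin{proof}
We give one construction for each of the two terms in the definition of $\kappa$.

\medskip
\emph{Degree $O(D^{2^{2d-3}})$.}
Apply Theorem \ref{thm:part} to $\cL$ with degree $D$. Let $P$ be the resulting polynomial and $\cA$ its family of cells. There are $O(D^{2d-1})$ cells, and $\alpha_A=O(D^{-2})$ because lifts have codimension $2$. This gives (a).

We recall how to eliminate a variable. Let $h(y,t)$ be a non-zero polynomial of degree $e$, where $t$ is a single variable, and let $g$ be its square-free part. Put $h'=g$ if $g$ does not involve $t$, and otherwise let $h'$ be the resultant of $g$ and $\partial g/\partial t$ with respect to $t$. Then $h'(y)$ is non-zero and has degree at most $2e^2$. Where $h'\ne0$, the polynomial $g(y,\cdot)$ has constant degree and simple roots. So over a connected open set on which $h'\neq0$, the zero set of $h$ consists of finitely many disjoint graphs of continuous functions.

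Order the $3d-3$ variables as $(p,u,\theta)$, and start from the non-zero polynomial
\[h_{3d-3}(p,u,\theta)=P\bigl(p,\theta,(1,\theta)\cdot u\bigr),\]
of degree at most $2D$. For $j=3d-3,\dots,d+1$, eliminate the last variable of $h_j$ to get $h_{j-1}=h_j'$. There are $2d-3$ steps, so every $h_j$ has degree $O(D^{2^{2d-3}})$. For $d\le j\le 3d-3$ let
\[U_j=\{h_dh_{d+1}\cdots h_j\ne0\}\subseteq\R^j.\]
The components of $U_{j+1}$ are the open bands into which the root graphs divide the cylinders over the components of $U_j$. Hence, for $i\le j$, the coordinate projection maps each component of $U_j$ onto a component of $U_i$, with connected fibers. Moreover, the fiber of $U_j$ over any point of $U_i$ is dense in $\R^{j-i}$.

Let $G=h_d\cdots h_{2d-1}$, and let $\cY$ consist of the components of $U_{2d-1}$. Then (b) and (d) hold. For (c), suppose that $(p,u)\in Y$ sees $A$. The values of $\theta$ that witness this form an open set, so we may choose one with $(p,u,\theta)\in U_{3d-3}$. Let $Z$ be the component of $U_{3d-3}$ containing this point. The image of $Z$ under $(p,u,\theta)\mapsto(p,\theta,(1,\theta)\cdot u)$ is connected and avoids $\{P=0\}$, so it lies in $A$. Since $Z$ projects onto $Y$, every point of $Y$ sees $A$.

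\medskip
\emph{Degree $O(D^{16d^2})$.}
Let $K\ge2$ bound both implied constants in Theorem \ref{thm:part}, and put $c=\lceil K^{3(d+1)}\rceil$. Partition $\cL$ with degree $c$. For each cell, partition the members that meet it, again with degree $c$, and continue to depth $\ell$. Here $\ell$ is the least positive integer with $c^{\ell/2}\ge D$.

Intersecting the $\ell$ cells along each branch gives at most $(Kc^{2d-1})^\ell$ open sets with dense union. Each is met by at most a fraction $(K/c^2)^\ell$ of $\cL$. Each is also a union of cells of a cylindrical decomposition adapted to the $\ell$ polynomials along its branch. This decomposition has $O(\ell^{O(1)})$ cells, all of bounded complexity. Let $\cA$ consist of the open cells occurring in these unions. By the choice of $c$,
\[\sum_{A\in\cA}\alpha_A^d=O\bigl(\ell^{O(1)}(K^{d+1}/c)^\ell\bigr)=O(c^{-\ell/2})=O(1/D),\]
and $\abs{\cA}=O(c^{2d\ell})=O(D^{4d})$.

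For $A\in\cA$, the set $\widehat A$ of points that see $A$ has bounded complexity. Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS} showed that, given $m$ polynomials of bounded degree on $\R^N$ with $N$ fixed, one can partition $\R^N$ into $O(m^{2N})$ sets of bounded complexity on which all their signs are constant. So the $(p,u)$-space has a partition into $O(\abs{\cA}^{4d})=O(D^{16d^2})$ sets of bounded complexity, each of which is contained in or disjoint from each $\widehat A$. Split each of these sets into $O(1)$ cylindrical cells of bounded complexity, with the variables ordered as $(p,u)$. Such a cell has connected fibers over $\R^d$.

Choose a non-zero polynomial $G_0(p,u)$ vanishing on the cells that are not open. Choose a non-zero polynomial $W(p)$ vanishing on the boundaries of the projections of the open cells to $\R^d$. With one factor of bounded degree for each cell, both have degree $O(D^{16d^2})$. Put $G=G_0W$. Let $\cY$ consist of the non-empty sets $Z\cap(\Omega\times\R^{d-1})$, where $Z$ is an open cell and $\Omega$ is a component of $\{W\ne0\}$. Properties (b) and (c) are immediate. If $\Omega$ meets the projection of $Z$, then it lies in that projection, because it is connected and avoids the boundary. This gives (d).
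\end{proof}

With the lemma in hand we turn to Theorem \ref{thm:slopes}, whose statement we repeat.

\begin{Theorem}
Let $F$ be a family of $n$ surfaces of complexity at most $b$ in $\R^d$, and let $D$ be a positive integer. After an arbitrarily small affine perturbation of each member of $F$, there are a non-zero polynomial $G$ of degree $O(D^\kappa)$ and non-empty open sets $C^*\subseteq\R^{d-1}$, one for each component $C$ of $\{G\neq0\}$, with properties \textup{(1)} and \textup{(2)} of Theorem \ref{thm:slopes}.
\end{Theorem}

\begin{proof}
We write $\varphi_f$ for the affine function added to $f$, so that a perturbation is a point $\varphi\in\R^{dn}$.

We first check that, for any fixed non-zero $G$, the perturbations violating (1) form a semialgebraic set of dimension less than $dn$. Fix $f_1,\dots,f_j\in F$, and consider the tuples $(\varphi_{f_1},\dots,\varphi_{f_j},p)$ in which $p=(x,z)$ lies on all $j$ perturbed surfaces. Such a tuple is determined by $p$ and the linear parts of the $\varphi_{f_i}$. These tuples therefore form a set of dimension $d+j(d-1)$.

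For $j=d+1$ this is less than $dj$, so generically no $d+1$ surfaces meet. For $j=d$ it equals $d^2$. The tuples for which some $f_i$ is not $C^1$ near $x$ form a subset of smaller dimension. On the remaining tuples we may use $p$ and $u_i=\nabla(f_i+\varphi_{f_i})(x)$ as free coordinates. Thus the conditions $[u_1,\dots,u_d]=0$ and $G(p,u_i)=0$ also define subsets of dimension less than $d^2$. Projecting to the space of perturbations proves the assertion.

By quantifier elimination, the perturbations violating (1) lie in the zero set of a non-zero polynomial whose degree is bounded in terms of $n$, $d$, $b$ and $\deg G$. Let $M_0$ be such a bound, valid for all $G$ of the degree allowed by Lemma \ref{lem:cells}. Note that this degree does not depend on $\abs{\cL}$.

Choose a set of $M>2M_0$ real numbers, as close to $0$ as we wish, and let $\Lambda$ consist of the $M^d$ affine functions with coefficients in this set. Apply Lemma \ref{lem:cells} to the $nM^d$ lifts $L(f+\lambda)$ with $f\in F$ and $\lambda\in\Lambda$. Then pick the functions $\varphi_f\in\Lambda$ independently and uniformly at random. By the Schwartz--Zippel lemma, (1) fails with probability at most $M_0/M<1/2$.

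Call a set of $d$ perturbed surfaces \emph{degenerate} if some $A\in\cA$ meets all $d$ of their lifts. We count such sets one $A$ at a time. By independence and (a), their expected number is at most
\begin{equation}\label{eq:count}
\sum_{A\in\cA}\Bigl(\sum_{f\in F}\Pr\bigl[L(f+\varphi_f)\cap A\ne\emptyset\bigr]\Bigr)^d=\sum_{A\in\cA}(n\alpha_A)^d=O\left(\frac{n^d}{D}\right).
\end{equation}
By Markov's inequality, some perturbation satisfies (1) and has $O(n^d/D)$ degenerate sets. We fix it, and let $F$ denote the perturbed family. Any $d$ surfaces have $O(1)$ common vertices, so the degenerate sets account for $O(n^d/D)$ vertices.

In each set $\Omega\subseteq\R^d$ that is the image of a member of $\cY$, choose a point $p_\Omega$. Given a component $C$ of $\{G\neq0\}$, use (b) to choose $Y\in\cY$ containing it. Let $\Omega$ be the image of $Y$, and put
\[C^*=\{u : (p_\Omega,u)\in Y\}.\]
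This set is open and non-empty.

It remains to prove (2) at a vertex $v=(x,z)$ whose surfaces $f_1,\dots,f_d$ do not form a degenerate set. Let $Y_i$ be the member of $\cY$ chosen for $C_i$. The images of $Y_1,\dots,Y_d$ all contain $v$, so by (d) they are the same connected set $\Omega$. The set
\[\Sigma=\{(p,u_1,\dots,u_d) : (p,u_i)\in Y_i\text{ for all }i\}\]
is open and projects onto $\Omega$ with connected fibers, so it is connected. It contains $(v,\nabla f_1(x),\dots,\nabla f_d(x))$, as well as every $(p_\Omega,q_1,\dots,q_d)$ with $q_i\in C_i^*$. It is therefore enough to show that $[u_1,\dots,u_d]$ does not vanish on $\Sigma$.

Suppose that it vanishes at $(p,u_1,\dots,u_d)\in\Sigma$. Then the $u_i$ lie on an affine hyperplane of $\R^{d-1}$. Move $p$ and this hyperplane slightly, and replace each $u_i$ by its orthogonal projection to the new hyperplane. Since $\Sigma$ is open, we stay in $\Sigma$. Since the union of $\cA$ is dense, we can arrange that the new hyperplane is $\{u:(1,\theta)\cdot u=w\}$, with $(p,\theta,w)\in A$ for some $A\in\cA$. Now every $(p,u_i)$ sees $A$. By (c), every $(v,\nabla f_i(x))$ sees $A$ as well. Hence $A$ meets all of $L(f_1),\dots,L(f_d)$, contrary to our assumption on $v$.
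\end{proof}

To deduce Theorem \ref{thm:main} we will partition the vertices themselves, and we must control those that fall on the zero set. The next lemma does this by the differentiation argument for joints \cite{KSS,Qui,HabSch}, in its familiar form with orders of vanishing.

For a set $S$ of $d-1$ surfaces, let $\Gamma_S$ be the set of their common points $(x,z)$ such that the $d-1$ functions are $C^1$ near $x$ and have affinely independent gradients at $x$. It is a $C^1$ curve, possibly empty, and it is semialgebraic of bounded complexity.

\begin{Lemma}\label{lem:joints}
If $Q$ is a non-zero polynomial on $\R^d$ of degree at most $r$, where $r\ge1$, then $Q$ vanishes at $O(rn^{d-1})$ vertices.
\end{Lemma}

\begin{proof}
Split each $\Gamma_S$ into $O(1)$ points and $O(1)$ open analytic arcs of bounded complexity. We may discard the $O(n^{d-1})$ vertices among these points. For an arc $\gamma$, let $\mu(\gamma)\geq0$ be the least order of a partial derivative of $Q$ that does not vanish identically on $\gamma$, and fix such a derivative $Q_\gamma$. Its zeros on $\gamma$ are isolated, so by Theorem \ref{thm:comp} there are $O(r)$ of them.

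Let $v$ be a remaining vertex at which $Q$ vanishes, say to order $\mu\ge1$. It lies on $d$ arcs $\gamma_1,\dots,\gamma_d$ with linearly independent tangents. Suppose that $Q_{\gamma_i}(v)\ne0$ for all $i$. Then $\mu(\gamma_i)=\mu$ for all $i$. Each partial derivative of order $\mu-1$ therefore vanishes on all $d$ arcs, so its gradient at $v$ is zero. This contradicts the definition of $\mu$. Hence $v$ is one of the $O(r)$ zeros of $Q_\gamma$ on one of the $O(n^{d-1})$ arcs $\gamma$.
\end{proof}

We can now bound the size of a level. The last part of the proof is a signed version of the argument of \cite{Lov,BFL,ABFK}.

\begin{Theorem}
In an arrangement of $n\ge2$ surfaces of complexity at most $b$ in $\R^d$, each level has $O(n^{d-1/(s(\kappa+1))})$ vertices. For $d=3$, each level has $O(n^{3-1/27}\log^{2/3}n)$ vertices.
\end{Theorem}

\begin{proof}
Fix a level $k$, and put
\[D=\lceil n^{1/(\kappa+1)}\rceil,\qquad r=D^\kappa,\qquad m=\frac nr.\]
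Then $m\le D$ and $m=\Omega(n^{1/(\kappa+1)})$. We may assume that $n$ is large enough that $m\geq2$.

Apply Theorem \ref{thm:slopes}. By the implicit function theorem, every vertex survives a small enough perturbation and keeps its level, so it suffices to treat the perturbed family. Call a vertex \emph{bad} if it is an exception in (2), and \emph{good} otherwise. The number of bad vertices is $O(n^d/D)=O(rn^{d-1})$. Let $V$ be the set of good vertices of level $k$. Since $rn^{d-1}=n^d/m$ is within the claimed bounds, it is enough to bound $\abs V$, and we may assume that $\abs V\ge Krn^{d-1}$ for a large constant $K$.

Apply Theorem \ref{thm:part} to the points of $V$ with degree $r$, and let $Q$ be the resulting polynomial. There are $O(r^d)$ cells, each containing $O(\abs V/r^d)$ points of $V$. By Lemma \ref{lem:joints} and the choice of $K$, at least half of $V$ lies in the cells. Consequently, $\Omega(r^d)$ cells contain $\Omega(\abs V/r^d)$ points of $V$ each.

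A \emph{patch} of a surface $f$ is a connected component of
\[\{p=(x,f(x)) : f\text{ is }C^1\text{ near }x,\ Q(p)\,G(p,\nabla f(x))\ne0\}.\]
A \emph{strand} is a connected component of
\[\Bigl\{p=(x,z)\in\Gamma_S : Q(p)\prod_{f\in S}G(p,\nabla f(x))\ne0\Bigr\}\]
for some set $S$ of $d-1$ surfaces. Every patch lies in one cell, and every strand lies in one patch of each of its $d-1$ surfaces. By (1), a vertex in a cell lies in one patch of each of its $d$ surfaces.

To count patches and strands, adjoin the gradients as extra coordinates and use Theorem \ref{thm:comp}. Since $\deg G=O(r)$, there are $O(nr^{d-1})$ patches and $O(rn^{d-1})$ strands. Averaging over the $\Omega(r^d)$ cells found above, we obtain a cell $\tau$ with
\begin{equation}\label{eq:rich}
\abs{V\cap\tau}=\Omega\left(\frac{\abs V}{r^d}\right)
\end{equation}
that contains $O(m)$ patches, $O(m^{d-1})$ strands and $O(m^{d-1})$ bad vertices.

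As $p=(x,f(x))$ ranges over a patch $\pi$, the point $(p,\nabla f(x))$ stays in a single component $C$ of $\{G\ne0\}$. Give each patch $\pi$ in $\tau$ a \emph{label} $q(\pi)\in C^*$. The sets $C^*$ are open, so we can take the labels to be distinct and in general position in $\R^{d-1}$.

Let $v\in\tau$ be a vertex, with patches $\pi_1,\dots,\pi_d$ and corresponding gradients $u_1,\dots,u_d$. Define
\[\sigma_v=\operatorname{conv}\{q(\pi_1),\dots,q(\pi_d)\},\qquad \epsilon_v=[u_1,\dots,u_d]\cdot[q(\pi_1),\dots,q(\pi_d)].\]
The sign $\epsilon_v$ does not depend on the order of the patches, and $\epsilon_v=1$ when $v$ is good. For a point $\omega\in\R^{d-1}$ lying on no hyperplane spanned by labels, put
\[\Phi(\omega)=\sum_{v\,:\,\omega\in\sigma_v}\epsilon_v,\]
where $v$ runs over all vertices of level $k$ in $\tau$, good or bad. We claim that
\begin{equation}\label{eq:lovasz}
\abs{\Phi(\omega)}=O(m^{d-1}).
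\end{equation}

First consider a single strand, lying on the surfaces $f_1,\dots,f_{d-1}$, and write $u_i=\nabla f_i(x)$. Define $\xi(x)\in\R^{d-1}$ by requiring that, for every $y\in\R^{d-1}$, the product $\xi(x)\cdot y$ be the determinant with rows
\[(1,u_1),\ \dots,\ (1,u_{d-1}),\ (0,y).\]
Along the strand, $\xi$ is continuous, non-zero and orthogonal to every $u_i-u_1$. It is thus tangent to the projection of the strand to $\R^{d-1}$, and it orients the strand.

Travel along the strand in this direction. By (1), we meet other surfaces only at vertices, and one at a time. If the surface $f_d$ that we meet has gradient $u_d$, then
\[[u_1,\dots,u_d]=\operatorname{sign}\bigl(\xi\cdot(u_d-u_1)\bigr),\]
which is the sign of the derivative of $f_d-f_1$ along the strand. So our level drops by one when this sign is positive, and rises by one when it is negative. The level of the vertex itself is the smaller of the levels just before and just after it. The vertices of level $k$ are therefore exactly the steps from $k+1$ to $k$ and from $k$ to $k+1$. These two kinds of steps alternate, and so
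\begin{equation}\label{eq:strand}
\Bigl\lvert\sum_v[u_1,\dots,u_d]\Bigr\rvert\le1,
\end{equation}
where the sum is over the vertices of level $k$ on the strand and the gradients are taken at $v$.

Now move $\omega$ to infinity along a generic ray. Far away, $\Phi$ vanishes. It changes only when $\omega$ crosses the relative interior of a facet $\operatorname{conv}\{q(\pi_1),\dots,q(\pi_{d-1})\}$. The facets are crossed one at a time, and each at most once. Suppose that $[q(\pi_1),\dots,q(\pi_{d-1}),\omega]$ passes from $-1$ to $1$ at such a crossing; the opposite direction only reverses the sign of the change. The terms affected belong to the vertices $v$ of level $k$ in $\pi_1\cap\dots\cap\pi_{d-1}$. If $\pi_d$ is the remaining patch at $v$, then $\omega$ enters $\sigma_v$ when $[q(\pi_1),\dots,q(\pi_d)]=1$, and leaves it otherwise. Hence $\Phi$ changes by
\[\sum_v\epsilon_v\,[q(\pi_1),\dots,q(\pi_d)]=\sum_v[u_1,\dots,u_d].\]
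By \eqref{eq:strand}, the absolute value of this change is at most the number of strands belonging to $\pi_1,\dots,\pi_{d-1}$. Summing over the facets, we see that $\abs{\Phi(\omega)}$ is at most the number of strands in $\tau$. This proves \eqref{eq:lovasz}.

The bad vertices contribute $O(m^{d-1})$ to $\Phi(\omega)$, and all other terms equal $1$. Thus a generic point is interior to $\sigma_v$ for only $O(m^{d-1})$ vertices $v\in V\cap\tau$. Since interiors are open, the same is true of every point.

On the other hand, any $d$ patches share $O(1)$ vertices. By \eqref{eq:rich}, the vertices in $V\cap\tau$ therefore give $t=\Omega(\abs V/r^d)$ distinct simplices on $N=O(m)$ labels. Theorem \ref{thm:sel} yields
\[t^s=O\bigl(m^{d(s-1)}\cdot m^{d-1}\bigr),\]
so that $t=O(m^{d-1/s})$. We conclude that
\[\abs V=O(r^dt)=O\bigl(n^dm^{-1/s}\bigr)=O\bigl(n^{d-1/(s(\kappa+1))}\bigr).\]

For $d=3$ we have $\kappa=8$, and the last sentence of Theorem \ref{thm:sel} gives $t^3=O(m^8\log^2m)$. In this case
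\[\abs V=O\bigl(n^3m^{-1/3}\log^{2/3}n\bigr)=O\bigl(n^{3-1/27}\log^{2/3}n\bigr).\qedhere\]
\end{proof}

\end{document}
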